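\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bin}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\LExt}{\mathsf{LExt}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Cond}{\mathsf{Cond}}
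\newcommand{\Hash}{\mathsf{Hash}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\CB}{\mathsf{CB}}
\newcommand{\Gad}{\mathsf{Gad}}
\newcommand{\Sel}{\mathsf{Sel}}
\newcommand{\anmExt}{\mathsf{anmExt}}
\newcommand{\SROLBP}{\mathsf{SROLBP}}

\title{Affine Non-Malleable Extractors for Small Entropy\\ with Nearly Optimal Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An affine non-malleable extractor turns the uniform distribution on an unknown affine subspace of $\F_2^n$ into bits that remain nearly uniform given the output on an affinely tampered input. For entropy $k=\polylog(n)$, Li and Zhong (ICALP'24) gave an explicit construction with error $n^{-\Omega(1)}$ and output length $k^{\Omega(1)}$. The best published constructions with negligible error need entropy $\Omega(n/\log n)$.

We bring both the error and the output length close to optimal in the small entropy regime.
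\begin{itemize}
\item For all constants $\eta,\gamma>0$ and $t\ge1$ there is a constant $C$ such that, for every $k\ge\log^C n$, we obtain an explicit affine extractor that is non-malleable against $t$ tamperings, has error $2^{-k^{1-\eta}}$, and outputs $(1-\gamma)k/(t+1)$ bits.
\item More generally, error $\eps$ is achieved at entropy $\poly(t)\cdot s\cdot 2^{O(\sqrt{\log s\cdot\log\log n})}$, where $s=\log(n/\eps)$. The error is thus $2^{-k^{1-o(1)}}$ when $t$ is constant and $k=\log^{\omega(1)}n$.
\end{itemize}
No extractor has error below $2^{-k}$, and the output length cannot exceed $(k+1)/(t+1)$. The main new tool is a low-degree correlation breaker that makes $s$ short strings independent, with error decaying exponentially in the number of strings, at an entropy cost nearly linear in $s$. As an application we obtain stronger average-case lower bounds for strongly read-once linear branching programs.
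\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A randomness extractor converts a defective random source into almost uniform bits. The quality of a source $X$ is measured by its min-entropy $H_\infty(X)=-\log\max_x\Pr[X=x]$. Deterministic extraction requires some structure in the source, and linear structure is one of the most basic kinds. An \emph{affine source} of entropy $k$ is the uniform distribution on a $k$-dimensional affine subspace of $\F_2^n$. An \emph{affine extractor} is a function whose output is close to uniform on every such source. We write $U_m$ for the uniform distribution on $m$ bits and $\approx_\eps$ for statistical distance at most $\eps$. A construction is \emph{explicit} if it runs in time $\poly(n)$.

Bourgain~\cite{Bou07} constructed affine extractors with exponentially small error for every constant entropy rate. The resilient function approach of Chattopadhyay and Zuckerman~\cite{CZ19} later led to entropy $\polylog(n)$ with error $n^{-\Omega(1)}$~\cite{Li16}, and to entropy $O(\log n)$ with constant error~\cite{Li23}. Recently, Doron and Goodman~\cite{DG26} achieved error $2^{-n^{\Omega(1)}}$ at entropy $n^{4/5+\alpha}$, for any constant $\alpha>0$.

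Chattopadhyay and Li~\cite{CL17} introduced a stronger object, in which an adversary also sees the output on tampered copies of the input.

\begin{definition}
A function $F:\F_2^n\to\F_2^m$ is a \emph{$t$-non-malleable $(k,\eps)$ affine extractor} if, for every affine source $X$ of entropy at least $k$ and all affine maps $A_1,\dots,A_t:\F_2^n\to\F_2^n$ that have no fixed point in the support of $X$,
\[
\bigl(F(X),F(A_1X),\dots,F(A_tX)\bigr)\approx_\eps\bigl(U_m,F(A_1X),\dots,F(A_tX)\bigr).
\]
\end{definition}

The first constructions~\cite{CL17,Li23} required entropy rate close to $1$. Li and Zhong~\cite{LZ24} reached small entropy for both affine and two-source non-malleable extractors. In the affine case they obtained error $n^{-\Omega(1)}$ and output length $k^{\Omega(1)}$ for every $k\ge\log^Cn$, and one bit with constant error for $k=O(\log n)$. In later work~\cite{LZ26} they obtained error $2^{-\Omega(n)}$ for every constant entropy rate, and error $2^{-n^{1-\eta}}$ for entropy $O(n/\log n)$. For two sources, Li~\cite{Li26} gave non-malleable extractors with small error in the same entropy range.

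A random function has error $2^{-\Omega(k)}$ as soon as $k\ge C\log n$. The explicit constructions above are therefore far from optimal in either their entropy or their error.

\subsection{Our Results}

We show that entropy nearly linear in $\log(n/\eps)$ suffices, and that an optimal fraction of it can be extracted.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every constant $\gamma>0$ and all sufficiently large $n$. Let $t\ge1$, $0<\eps<1$ and $s=\log(n/\eps)$. If
\[
n\ \ge\ k\ \ge\ t^C\cdot s\cdot 2^{C\sqrt{\log s\cdot\log\log n}},
\]
then there is an explicit $t$-non-malleable $(k,\eps)$ affine extractor with output length at least $(1-\gamma)k/(t+1)$.
\end{theorem}

Taking $\eps=2^{-k^{1-\eta}}$ gives the following direct strengthening of the affine theorem of~\cite{LZ24} for polylogarithmic entropy.

\begin{corollary}\label{cor:main}
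For all constants $\eta,\gamma>0$ and $t\ge1$ there is a constant $C$ such that, for all sufficiently large $n$ and all $\log^Cn\le k\le n$, there is an explicit $t$-non-malleable $(k,2^{-k^{1-\eta}})$ affine extractor with output length at least $(1-\gamma)k/(t+1)$. If $k=\log^{\omega(1)}n$, the error can be taken to be $2^{-k^{1-o(1)}}$.
\end{corollary}

\begin{remark}[Optimality]
Let $k<n$. A Boolean function cannot be balanced on every affine hyperplane of a $(k+1)$-dimensional space, since all of its Fourier coefficients would then vanish. Hence $\eps\ge2^{-k}$. For the output length, tamper by $t$ distinct nonzero translations. Each of the $t+1$ outputs is then $\eps$-close to uniform given the others. If $(t+1)\eps\le1/2$, their joint support has at least $2^{(t+1)m-1}$ points, so $(t+1)m\le k+1$.
\end{remark}

The table compares the case $t=1$ with earlier work. Here $\rho,\eta,\gamma>0$ are arbitrary constants and $c>0$ is a small absolute constant.

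\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
Affine non-malleable extractor & Entropy $k$ & Output $m$ & Error $\eps$\\ \hline
\cite{CL17} & $n-n^{c}$ & $n^{\Omega(1)}$ & $2^{-n^{\Omega(1)}}$\\ \hline
\cite{Li23} & $(1-c)n$ & $\Omega(n)$ & $2^{-\Omega(n)}$\\ \hline
\cite{LZ26} & $\rho n$ & $\Omega(n)$ & $2^{-\Omega(n)}$\\ \hline
\cite{LZ26} & $O(n/\log n)$ & $n^{1-\eta}$ & $2^{-n^{1-\eta}}$\\ \hline
\cite{LZ24} & $O(\log n)$ & $1$ & constant\\ \hline
\cite{LZ24} & $k\ge\polylog(n)$ & $k^{\Omega(1)}$ & $n^{-\Omega(1)}$\\ \hline
Corollary~\ref{cor:main} & $k\ge\polylog(n)$ & $(1/2-\gamma)k$ & $2^{-k^{1-\eta}}$\\ \hline
\end{tabular}
\end{center}

Our extractors are in particular ordinary affine extractors, and they improve the entropy and error of~\cite{DG26} as well. We do not reach the existential bound of error $2^{-\Omega(k)}$ at entropy $O(\log n)$. We also do not improve the two-source theorems of~\cite{LZ24}. Section~\ref{sec:open} explains the obstacles.

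\subsection{Applications to Lower Bounds for Read-Once Linear Branching Programs}

A linear branching program queries a linear form of the input at every node. It is \emph{strongly read-once} if, at every node, the span of the queries that can precede the node meets the span of the remaining queries only in $0$~\cite{GPT22}. Let $\SROLBP_\delta(f)$ be the least size of such a program that agrees with $f$ on at least a $1/2+\delta$ fraction of the inputs.

Gryaznov, Pudl\'ak and Talebanfard~\cite{GPT22} proved that if a Boolean function $f$ is a $(k,\eps)$ affine extractor that is non-malleable under nonzero translations, then $\SROLBP_{O(\sqrt\eps)}(f)=\Omega(\eps2^{n-k})$. In~\cite{LZ24} this gives size $2^{n-\polylog(n)}$ for advantage $n^{-\Omega(1)}$. Applying Corollary~\ref{cor:main} with $\eta/2$ in place of $\eta$ gives a much smaller advantage.

\begin{corollary}
For every constant $\eta>0$ there is a constant $C$ such that, for all sufficiently large $n$ and all $\log^Cn\le k\le n$, some explicit Boolean function $f$ satisfies $\SROLBP_{2^{-k^{1-\eta}}}(f)\ge2^{n-2k}$.
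\end{corollary}

\subsection{Technical Overview}

We describe informally how to achieve error $2^{-s}$. Our basic resource is a linear seeded extractor with $\poly(n)$ seeds. On any affine source, almost every seed gives a short linear map with exactly uniform output.

\subsubsection{Selecting seeds instead of voting on the output}

The construction of~\cite{LZ24} computes one row from each seed and feeds the rows to a resilient function. A bad row influences such a function with probability at least $1/\poly(n)$, which limits the error.

We use the rows only to \emph{select} a list $\Sel(x)$ of seeds. Bad rows may bias the selection, and all we ask is that most selected linear maps are independent on the source, except with probability $2^{-s}$. The output is a hard polynomial applied to linear forms obtained from that list. The list depends on $x$, but each event $\Sel(x)=\xi$ is approximated by a short combination of low-degree polynomial phases. The hard polynomial is uncorrelated with all of these.

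Using a hard function to hide a dependence of low complexity is in the spirit of Trevisan and Vadhan~\cite{TV00}. The correlation bound that we need is obtained by the rank method of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola~\cite{CHL26}.

\subsubsection{Breaking many correlations with nearly linear entropy}

The selection runs $s$ lightest-bin elections~\cite{Fei99}, a protocol brought to randomness extraction by Li~\cite{Li13}. Its analysis needs about $s$ short rows to be independent with error about $2^{-s}$. A standard correlation breaker is analyzed by fixing a seed of length at least $s$ in every row involved. This costs entropy $s^2$, and cannot give error below $2^{-\sqrt k}$.

We avoid this loss by trading the length of the rows for their independence. Initially each row has about $s$ bits and is random only on its own. One stage multiplies the number of jointly random rows by $B$ and divides their length by $O(B)$. In a stage, each row is cut into short seeds, and each seed starts its own short computation. No single computation is reliable, but their failures are independent. After $L$ stages with $B^L\approx s$, the rows are short and any $s$ good rows are almost independent.

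\subsubsection{Separating rows by degree and by time}

In one stage we must show that a parity of $Bu$ rows is unbiased, knowing only that any $u$ rows are independent. We place the rows in overlapping classes, so that some class contains about $u$ of the rows in question.

A computation in class $g$ makes about $2g$ adaptive linear queries and then evaluates a hard polynomial whose degree \emph{decreases} with $g$. Earlier classes finish before class $g$ makes its last queries, so they can be fixed at small cost. Later classes cannot be fixed, but they have lower degree than class $g$ and so cannot cancel it. Separating rows by degree appears already in~\cite{Bou07,Li11}, and separating them by time is the idea behind look-ahead extraction~\cite{DW09}. The point here is that the two orders run in opposite directions.

A small constant fraction of the computations in class $g$ may still be dependent on the others. We isolate them by a blockwise density argument, as in~\cite{GLMWZ16}, followed by one field multiplication. As a result, a stage loses only a constant factor in the error exponent.

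\subsubsection{Non-malleability and output length}

Once the selected lists are fixed, we have a long linear function of the source with high entropy rate. Following~\cite{CGL16,CL17,LZ24}, we derive from it an advice string and apply an affine correlation breaker, now with only $t$ tamperings. Finally we use the output as a seed to extract the remaining entropy, by the method of Gabizon, Raz and Shaltiel~\cite{GRS06,Sha08}.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:hard} constructs the hard polynomials. Section~\ref{sec:cb} contains the new correlation breaker, which Section~\ref{sec:sel} uses to select seeds. Theorem~\ref{thm:main} is proved in Section~\ref{sec:nm}. Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are base $2$, and $n$ is always sufficiently large. We write $y|_r$ for the first $r$ bits of $y$, and identify $\F_{2^r}$ with $\F_2^r$ through a basis. Polynomials are over $\F_2$ unless stated otherwise. For a random bit $Y$, let $\bias(Y)=|\E(-1)^Y|$.

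\subsection{Affine Sources and Fourier Expansions}

The \emph{direction} of an affine source is the linear subspace of which its support is a coset. The kernel and rank of an affine map are those of its linear part. An affine map is \emph{onto on $U$} if its linear part restricted to $U$ is surjective. Equivalently, its output is uniform on every affine source with direction $U$.

We often condition on the answers to adaptively chosen affine maps, called \emph{queries}. If the answers have $b$ bits in total, the result is an affine source that has lost at most $b$ bits of entropy. Its direction is the old direction intersected with the kernels of the queries. In particular, the new direction is determined by the queries alone, before their answers are known.

We use two elementary Fourier facts. First, if $P_1,\dots,P_r$ have degree at most $D\ge 1$, then
\begin{equation}\label{eq:indicator}
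\one[P_1=c_1,\dots,P_r=c_r]=\prod_{i=1}^r\frac{1+(-1)^{P_i+c_i}}2
\end{equation}
is an average of functions $(-1)^P$ with $\deg P\le D$.

Second, let $Y_1,\dots,Y_m$ be random $b$-bit blocks. Suppose that, for all $v\ge1$, every parity involving exactly $v$ blocks has bias at most $\delta^v$. Then Fourier inversion gives, for every $y$,
\begin{equation}\label{eq:point}
\Pr[(Y_1,\dots,Y_m)=y]\le2^{-bm}(1+2^b\delta)^m.
\end{equation}

\subsection{Linear Seeded Extractors}

\begin{theorem}[\cite{Li16}]\label{thm:lext}
There are constants $c_0,c_1\ge1$ such that, with $\nu=\lceil c_1\log n\rceil$, the following holds. For every $M$ with $c_0\log^4n\le M\le\sqrt n$ there is an explicit strong seeded extractor $\LExt:\F_2^n\times\bin^\nu\to\F_2^M$ for min-entropy $M^2$ with error $n^{-2}$, which is linear for each fixed seed.
\end{theorem}

Throughout, $\nu$ has this value, $N=2^\nu\ge n$, and $[N]$ is identified with $\bin^\nu$. We write $\LExt_\sigma$ for the linear map with seed $\sigma$. A linear map that is not onto has output at distance at least $1/2$ from uniform. So if $\dim U\ge M^2$, all but a $2n^{-2}$ fraction of the maps $\LExt_\sigma$ are onto on $U$.

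\begin{definition}
To \emph{scan} a list $\sigma_1,\dots,\sigma_m\in[N]$ against a subspace $U$, process the entries in order. If $\LExt_{\sigma_j}$ is onto on the current subspace, accept $j$ and intersect the current subspace with $\ker\LExt_{\sigma_j}$. Otherwise reject $j$.
\end{definition}

\begin{lemma}\label{lem:scan}
The accepted maps are jointly onto on $U$. If $\dim U\ge M^2+mM$ and the list is uniform in $[N]^m$, then for every $f>0$ the probability of at least $f$ rejections is at most $(2/n)^f$.
\end{lemma}

\begin{proof}
Each accepted map is onto on the common kernel of the previously accepted maps, which gives the first claim. Given the earlier entries, an entry is rejected with probability at most $2n^{-2}$. Since $m\le n$, a union bound over sets of $\lceil f\rceil$ positions gives $(2mn^{-2})^{\lceil f\rceil}\le(2/n)^f$.
\end{proof}

For longer seeds we use a standard hash family. Let $r\ge\log n$ and $y=(a,b)\in\F_{2^{4r}}^2$, so that $y$ has $8r$ bits. Define the linear map
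\[
\Hash^r_y(x)=(b\cdot x(a))|_r,\qquad\text{where } x(a)=\textstyle\sum_{i=1}^nx_ia^{i-1}.
\]

\begin{lemma}\label{lem:hash}
Let $y$ be uniform. For every $x\ne0$, $\Pr[\Hash^r_y(x)=0]\le2^{1-r}$. For every subspace $U$ with $\dim U\ge2r$, $\Hash^r_y$ is onto on $U$ except with probability $2^{1-r}$.
\end{lemma}

\begin{proof}
For $x\neq0$ we have $\Pr[x(a)=0]\le n2^{-4r}\le2^{-3r}$, and otherwise $b\cdot x(a)$ is uniform. This proves the first claim. For the second, assume $\dim U=2r$. The map $x\mapsto x(a)$ is injective on $U$ except with probability $2^{-r}$. In that case each of the $2^r-1$ nonzero parities of the output vanishes on $U$ with probability $2^{-2r}$ over $b$.
\end{proof}

\subsection{Condensers, Extractors and Codes}

\begin{theorem}[\cite{Che10}, based on \cite{GUV09}]\label{thm:cond}
Fix a constant $\alpha>0$. For all $K\le n$ and $\delta>0$ there is an explicit function $\Cond(x,y)$, linear in $x\in\F_2^n$, with seed length $O(\log(n/\delta))$ and output length at most $(1+\alpha)K+O(\log(n/\delta))$, with the following property. If $H_\infty(X)\ge K$ and $Y$ is an independent uniform seed, then $(\Cond(X,Y),Y)\approx_\delta(Z,Y)$ for some $Z$ that has min-entropy at least $K$ given each value of $Y$.
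\end{theorem}

In particular, on a subspace of dimension at least $K$, all but a $2\delta$ fraction of the maps $\Cond(\cdot,y)$ have rank at least $K$.

\begin{theorem}[\cite{GUV09}]\label{thm:guv}
Fix a constant $\alpha>0$. For all $K\le n$ and $\delta>0$ there is an explicit seeded extractor for $n$-bit sources of min-entropy $K$, with error $\delta$, seed length $O(\log(n/\delta))$ and output length at least $(1-\alpha)K$.
\end{theorem}

By repeating and padding an asymptotically good code~\cite{Jus72}, we fix a constant $\beta>0$, with $1/\beta$ an integer, that has the following property. For all $r\le\beta R$ there is an explicit linear map $\Enc:\F_2^r\to\F_2^R$ sending every nonzero vector to a vector of weight at least $\beta R$. Its transpose satisfies $\langle a,\Enc^{\mathsf T}(y)\rangle=\langle\Enc(a),y\rangle$. So every nonzero parity of $\Enc^{\mathsf T}(y)$ involves at least $\beta R$ bits of $y$.

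\subsection{Affine Correlation Breakers}

\begin{theorem}[\cite{Li23}, as stated in \cite{LZ24}]\label{thm:acb}
For all $t,a,m$ and $\delta>0$ there are
\[
K=O(ta+tm+t^2\log(n/\delta)),\qquad d=O(ta+tm+t\log^3(t+1)\log(n/\delta))
\]
and an explicit function $\mathsf{ACB}:\F_2^n\times\bin^d\times\bin^a\to\bin^m$ with the following property. For $0\le j\le t$, let $X_j=X_j'+X_j''$ and $S_j$ be random variables, and let $\alpha_j$ be fixed strings with $\alpha_j\ne\alpha_0$ for $j\geq 1$. Suppose that $H_\infty(X'_0)\ge K$, that $S_0$ is uniform, and that $(X'_j)_j$ is independent of $(X''_j,S_j)_j$. Then $\mathsf{ACB}(X_0,S_0,\alpha_0)$ is $O(t\delta)$-close to uniform given $(\mathsf{ACB}(X_j,S_j,\alpha_j))_{j\ge1}$.
\end{theorem}

\begin{corollary}\label{cor:cb}
There is a constant $c_2$ such that the following holds whenever $E\ge\log n$ and $c_2t^3(a+m+E)\le r\le n$. There is an explicit $\CB:\F_2^r\times\bin^a\to\bin^m$ such that, if $Y_0,\dots,Y_t$ are affine functions of one affine source, $Y_0$ is uniform, and $\alpha_j\ne\alpha_0$ for all $j\geq 1$, then $\CB(Y_0,\alpha_0)$ is $2^{-E}$-close to uniform given $(\CB(Y_j,\alpha_j))_{j\ge1}$.
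\end{corollary}

\begin{proof}
Take $\delta=\Theta(2^{-E}/t)$, so that $K,d=O(t^2(a+m+E))$. Use the first $d$ bits of $Y_j$ as $S_j$ and the remaining bits, padded with zeros, as $X_j$. Write the affine source as the sum of two independent affine sources, the first uniform on the part of its direction that lies in the kernels of all $S_j$. This splits each $X_j$ as required, with $H_\infty(X_0')\ge r-(t+2)d\ge K$.
\end{proof}

\subsection{Probabilistic Polynomials}

A Boolean function $f$ has \emph{probabilistic degree} at most $D$ with error $\delta$ if some random polynomial $P$ of degree at most $D$ satisfies $\Pr[P(x)\ne f(x)]\le\delta$ for every $x$. The default error is $1/4$. The OR and AND functions, on any number of inputs, have probabilistic degree $O(\log(1/\delta))$ with error $\delta$~\cite{Raz87}.

\begin{lemma}\label{lem:thr}
If $c=O(\nu)$, the function ``at least $c$ inputs equal $1$'' has probabilistic degree $O(\nu^4)$ with error $1/\poly(n)$, for any fixed polynomial.
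\end{lemma}

\begin{proof}
Distribute the inputs at random into $c^2$ buckets, and repeat this independently $O(\nu)$ times. Accept if in some repetition at least $c$ buckets contain a $1$. Any $c$ given inputs land in distinct buckets with probability at least $1/2$, so this rule has error $1/\poly(n)$. It is a function of $O(\nu^3)$ ORs, each of which we replace by a probabilistic polynomial of degree $O(\nu)$.
\end{proof}

\begin{lemma}\label{lem:leak}
Let $f$ be a Boolean function of probabilistic degree at most $D$, let $X$ be a random input, and let $h$ be a Boolean function such that $\bias(h(X)+P(X))\le\delta$ for all $P$ of degree at most $D$. Then, for every integer $r\ge1$,
\[
\bigl|\E[f(X)(-1)^{h(X)}]\bigr|\le2^{-r}+2^{5r}\delta .
\]
\end{lemma}

\begin{proof}
By Hoeffding's inequality and averaging, $f(X)$ equals the majority of some $8r+1$ fixed polynomials of degree at most $D$, except with probability $2^{-r}$. By Parseval's identity, the Fourier coefficients of this majority have total absolute value at most $2^{(8r+1)/2}\le2^{5r}$.
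\end{proof}

\section{Polynomials That Are Hard for Every Lower Degree}\label{sec:hard}

For every $\Delta$ we need a polynomial of degree $\Delta$, on $\poly(\Delta)$ variables, whose XORs have exponentially small correlation with degree $\Delta-1$. The proof uses the rank argument that~\cite{CHL26} introduced for the XOR of majorities. A rank criterion of this kind for elementary symmetric polynomials appears in~\cite{More26}. We include a short self-contained version that covers every $\Delta$.

Let $\omega$ be a homogeneous multilinear polynomial of degree $\Delta\ge1$ in $m$ variables. Let $\rho(\omega)$ be $2^{-m}$ times the rank of multiplication by $\omega$ on the algebra $\F_2[x_1,\dots,x_m]/(x_1^2,\dots,x_m^2)$. Adding unused variables does not change $\rho(\omega)$. Since $\omega^2=0$ in this algebra, $\rho(\omega)\le1/2$.

\begin{lemma}\label{lem:rank}
\begin{enumerate}
\item If $\deg P<\Delta$, then $\bias((\omega+P)(U_m))\le1-2\rho(\omega)$.
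\item If $\omega,\omega'$ use disjoint variables, then $\rho(\omega\omega')=\rho(\omega)\rho(\omega')$. If they also have the same degree, then $1-2\rho(\omega+\omega')=(1-2\rho(\omega))(1-2\rho(\omega'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f=\omega+P$. On the space of functions $\F_2^m\to\F_2$, multiplication by $f$ has rank $|f^{-1}(1)|$. Choose $\rho(\omega)2^m$ multilinear monomials $q_i$ whose products $\omega q_i$ are linearly independent in the algebra. Take a nontrivial sum of the functions $fq_i$, and let $j$ be the largest degree of a $q_i$ in it. The part of degree $j+\Delta$ of its multilinear representation is a nontrivial sum of products $\omega q_i$, and so is nonzero. Hence $\Pr[f=1]\ge\rho(\omega)$. The same argument for $f+1$ gives $\Pr[f=0]\ge\rho(\omega)$.

(2) The first identity is the multiplicativity of rank under tensor products. For the second, note that a square-zero operator is a direct sum of $2\times2$ Jordan blocks and $1\times1$ zero blocks, and that $1-2\rho$ is the fraction of the dimension taken by the latter. The operator for $\omega+\omega'$ acts on the tensor product of each pair of blocks. On such a product it has rank exactly half the dimension, unless both blocks are $1\times1$.
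\end{proof}

\begin{theorem}\label{thm:hard}
For all $\Delta\ge1$ and $\ell\ge12\Delta^4$ there is a polynomial $H_\Delta:\F_2^\ell\to\F_2$ of degree $\Delta$, computable in time $\poly(\ell)$, with the following property. Let $X$ be an affine source, and let $Y_1,\dots,Y_r\in\F_2^\ell$ be affine functions of $X$ that are jointly uniform. Then, for every $P$ with $\deg P<\Delta$,
\[
\bias\Bigl(P(X)+\sum_{i=1}^rH_\Delta(Y_i)\Bigr)\le2^{-r}.
\]
\end{theorem}

\begin{proof}
Let $H_1$ be a single variable. For $\Delta\ge2$, let $H_\Delta$ be the sum of six products $H_{\lfloor\Delta/2\rfloor}\cdot H_{\lceil\Delta/2\rceil}$, with all twelve factors on disjoint variables. This uses at most $12^{\lceil\log\Delta\rceil}\le12\Delta^4$ variables.

We claim that $\rho(H_\Delta)\ge1/4$. This holds for $\Delta=1$. Inductively, each product has $\rho\ge1/16$, so $1-2\rho(H_\Delta)\le(7/8)^6<1/2$. Now choose affine coordinates on the support of $X$ that include the bits of all the $Y_i$, and apply both parts of Lemma~\ref{lem:rank}.
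\end{proof}

\section{Correlation Breakers with Multiplicative Error}\label{sec:cb}

In this section we compute $\poly(n)$ short rows from an affine source, by polynomials of low degree. The bias of a parity of good rows will decay exponentially in the number of rows that it involves.

\subsection{The Gadget}

\begin{algorithm}[H]
\caption{$\Gad_g(x,\sigma)$}\label{alg:gad}
\textbf{Input:} $x\in\F_2^n$, a seed $\sigma\in[N]$ and a class $g\in[G]$.\\
\textbf{Output:} One bit.\\
\textbf{Subroutines and Parameters:} Positive integers $D$ (a degree), $G$ (the number of classes) and $K$ (a strength). Set
\[
\Gamma=(2G+6)\nu+1,\quad\Delta_g=D+(G-g+1)\Gamma,\quad\ell=12\Delta_1^4,\quad J=100G\ell K,\quad M=J\nu.
\]
Let $\LExt$ be from Theorem~\ref{thm:lext} with output length $M$, and let $H_{\Delta_g}$ be from Theorem~\ref{thm:hard} on $\ell$ variables.
\smallskip\hrule\smallskip
\begin{enumerate}
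\item (Time $0$.) Cut $\LExt_\sigma(x)$ into $J$ strings of $\nu$ bits. Each of them is the value $\tau_0$ of one \emph{thread}, which proceeds as follows.
\begin{enumerate}
\item (Times $r=1,\dots,2g-1$.) Let $\tau_r=\LExt_{\tau_{r-1}}(x)|_\nu$.
\item (Time $2g$.) Let $z=(z',z'')=\LExt_{\tau_{2g-1}}(x)|_{6\nu}$, with $z',z''\in\F_{2^{3\nu}}$. Let $\zeta=(z'z'')|_\nu$.
\item (Time $2g+1$.) Let $y=\LExt_\zeta(x)|_\ell$. The thread outputs $H_{\Delta_g}(y)$.
\end{enumerate}
\item Output the XOR of the outputs of the $J$ threads.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:gaddeg}
For fixed $\sigma$, the function $\Gad_g(\cdot,\sigma)$ has degree less than $\Delta_g+\Gamma$. In particular, if $g'>g$ then $\Gad_{g'}(\cdot,\sigma)$ has degree less than $\Delta_g$.
\end{lemma}

\begin{proof}
Write the output of a thread as a sum over the possible values of $(\tau_0,\dots,\tau_{2g-1},z)$. The indicator of one such value is a product of $(2g+6)\nu<\Gamma$ affine functions of $x$. Given that value, the output has degree at most $\Delta_g$.
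\end{proof}

The next lemma says that one class with mostly independent seeds makes a sum of gadgets hard, whatever the other gadgets are.

\begin{lemma}\label{lem:gad}
Let $(g_1,\sigma_1),\dots,(g_T,\sigma_T)$ be fixed pairs, and let $X$ be an affine source of entropy at least $M^2+5GJMT$. Suppose that some class $g$ occurs in exactly $m_0\ge1$ of the pairs, and that scanning the seeds of these pairs against the direction of $X$ rejects at most $m_0/50$ of them. Then, for every $P$ of degree at most $D$,
\[
\bias\Bigl(P(X)+\sum_{j=1}^T\Gad_{g_j}(X,\sigma_j)\Bigr)\le2^{-Km_0}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gaddeg}, we may absorb all gadgets of classes greater than $g$ into $P$, which still has degree less than $\Delta_g$. From now on we consider only the gadgets of classes at most $g$, and reveal the answers to their queries in order of time. They reveal at most $(2G+2)JMT$ bits in total. So every subspace below has dimension at least $M^2+JMT$, and Lemma~\ref{lem:scan} applies to it.

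Let $V_r$ be the affine source obtained by conditioning on all answers before time $r$, and let $U_r$ be its direction. The queries at time $r$, and hence also $U_{r+1}$, are determined by the answers before time $r$. Let $m_1=Jm_0$ be the number of threads of class $g$.

\medskip\noindent\textbf{Step 1: most threads stay independent.}
For $0\le r\le2g$ we define a set $\mathcal T_r$ of threads of class $g$. It is determined by the answers before time $r$, and the time-$r$ answers of its threads are jointly uniform on $V_r$.

Let $\mathcal T_0$ consist of the threads of the gadgets accepted by the scan in the hypothesis. Given $\mathcal T_r$ with $r<2g$, scan the values $\tau_r$ of its threads against $U_{r+1}$, and let $\mathcal T_{r+1}$ be the accepted threads. Given the answers before time $r$, these values are jointly uniform and $U_{r+1}$ is fixed. By Lemma~\ref{lem:scan}, this step loses at most $m_1/(100G)$ threads, except with probability $(2/n)^{m_1/(100G)}$. Therefore
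\[
|\mathcal T_{2g}|\ge(1-1/50-1/50)\,m_1=0.96\,m_1,
\]
except with probability $2G(2/n)^{m_1/(100G)}$.

Fix answers before time $2g$ for which this holds. A gadget of class $g'<g$ makes its last query at time $2g'+1<2g$, so its output is now constant.

\medskip\noindent\textbf{Step 2: isolating the dependent threads.}
For a set $I$ of threads of class $g$, let $z_I$ be the tuple of their answers at time $2g$. Let $\mathrm{def}(I)$ be $6\nu|I|$ minus the rank of $z_I$ on $U_{2g}$. This quantity is monotone in $I$, and by Step~1 it is at most $0.04\cdot6\nu m_1=0.24\,\nu m_1$.

Let $F$ be a largest set with $\mathrm{def}(F)\ge0.6\,\nu|F|$, possibly empty. Then $|F|\le0.4\,m_1$, so the number $m$ of threads outside $F$ is at least $m_1/2$. By maximality, every nonempty $I$ disjoint from $F$ satisfies
\[
\mathrm{def}(F\cup I)-\mathrm{def}(F)<0.6\,\nu|I|.
\]
Condition on $z_F$. Then each such $z_I$ is uniform on an affine subspace of codimension less than $0.6\,\nu|I|$.

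A parity of the strings $\zeta_j$ that involves exactly the threads in $I$ has the form $\sum_{j\in I}\Tr(c_jz'_jz''_j)$, with every $c_j\ne0$. On the full space, all Fourier coefficients of this quadratic form have absolute value $2^{-3\nu|I|}$. By~\eqref{eq:indicator}, its bias on the subspace is at most $2^{0.6\nu|I|-3\nu|I|}\le N^{-2|I|}$. Since $m\le n\le N$, inequality~\eqref{eq:point} shows that $(\zeta_j)_{j\notin F}$ takes each value with probability at most
\[
N^{-m}(1+1/N)^m\le3N^{-m}.
\]

\medskip\noindent\textbf{Step 3: the last queries.}
Let $U'$ be the intersection of $U_{2g}$ with the kernels of all queries at time $2g$ and the kernels of the last queries of the threads in $F$. This subspace is determined by $z_F$. Scan $(\zeta_j)_{j\notin F}$ against $U'$. By Step~2 and Lemma~\ref{lem:scan}, the number $f$ of rejected threads is at most $m/(4\ell)$, except with probability $3(2/n)^{m/(4\ell)}$.

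Condition on all answers at time $2g$, and on the last answers of the threads in $F$. The source now has direction $U'$, the threads in $F$ have constant outputs, and the strings $y$ of the $m-f$ accepted threads are jointly uniform.

Split the expectation according to the at most $2^{f\ell}$ values of the strings $y$ of the rejected threads. For each value the rejected threads have constant outputs, and by~\eqref{eq:indicator} its indicator is an average of phases of degree at most $1$. Theorem~\ref{thm:hard} now bounds the bias by
\[
2^{f\ell}\cdot2^{-(m-f)}\le2^{-m/2}.
\]

Adding the exceptional probabilities, the total bias is at most
\[
2G(2/n)^{m_1/(100G)}+3(2/n)^{m_1/(8\ell)}+2^{-m_1/4}.
\]
Since $m_1=100G\ell Km_0$, $\ell\ge12$ and $G\le n$, this is at most $2^{-Km_0}$.
\end{proof}

\subsection{Trading Length for Independence}

Fix the constants $\gamma_0=\beta/(300c_1)$ and $C_1=\lceil8/\gamma_0\rceil$. They satisfy $C_1\ge1/\beta$ and
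\begin{equation}\label{eq:gamma0}
(2/n)^{\beta/50}\le N^{-2\gamma_0}.
\end{equation}
Fix $\nu_0=O(\nu)$, with $\nu_0\ge\nu$, to be an upper bound on the seed length in Theorem~\ref{thm:cond} for $\alpha=\gamma_0/2$ and $\delta=1/200$. Put $N_0=2^{\nu_0}$ and $\mathcal I=\bin^{2\nu_0}$.

\begin{definition}
A \emph{table} of width $R$ and degree $D$ is a family of maps $T_i:\F_2^n\to[N]^R$, $i\in\mathcal I$, in which every output bit has degree at most $D$. Fix an affine source $X$ and a set of \emph{good} rows.
\begin{itemize}
\item The table is \emph{$u$-dense} if, for every set $C$ of at most $u$ good rows, $(T_i(X))_{i\in C}$ has min-entropy at least $(1-\gamma_0)|C|R\nu$.
\item The table is \emph{$u$-unbiased} if, for $1\le v\le u$, every parity of the bits $T_i(X)$ that involves exactly $v$ rows, all of them good, has bias at most $N^{-3Rv}$.
\end{itemize}
\end{definition}

Suppose that a table is $u$-unbiased with $u\le n$, and let $C$ be a set of at most $u$ good rows. By~\eqref{eq:point},
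\begin{equation}\label{eq:flat}
\max_y\Pr[(T_i(X))_{i\in C}=y]\le2N^{-R|C|}.
\end{equation}
In particular, such a table is $u$-dense.

We now define the classes. Let $B\ge\nu$ be an integer, and let $d$ be least with $2^d\ge4B^2\nu_0$. View each $i\in\mathcal I$ as a polynomial of degree less than $2\nu_0$ with binary coefficients. A \emph{class} is a pair $(a,\pi)$, where $a\in\F_{2^d}$ and $\pi$ is a binary string of length at most $d$. Row $i$ belongs to this class if $\pi$ is a prefix of $i(a)$. There are $G=O(B^4\nu^2)$ classes, which we number arbitrarily.

\begin{lemma}\label{lem:class}
Let $u\ge 1$ be an integer. For every set $S$ of $v$ rows with $1\le v\le Bu$, some class contains at least $v/(2B)$ and at most $u$ rows of $S$.
\end{lemma}

\begin{proof}
Two distinct rows agree at a random $a$ with probability at most $1/(2B^2)$. So for some $a$, at most $v^2/(2B^2)\le u^2/2$ ordered pairs of distinct rows of $S$ agree. For this $a$, every class $(a,\pi)$ with $|\pi|=d$ contains at most $u$ rows of $S$.

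Start from the empty string. While the current class contains more than $u$ rows of $S$, append the bit that keeps at least half of them. The final class contains either all of $S$, or more than $u/2\ge v/(2B)$ of its rows.
\end{proof}

\begin{algorithm}[H]
\caption{One stage, $T\mapsto T'$}\label{alg:stage}
\textbf{Input:} A table $T$ of width $R=C_1BR'$ and degree $D$, evaluated at $x$.\\
\textbf{Output:} A table $T'$ of width $R'$, evaluated at $x$.\\
\textbf{Subroutines and Parameters:} Let $\Gad$ be Algorithm~\ref{alg:gad} with the parameters $D$, $G$ and $K=4B\nu/\beta$. Let $\Enc:\F_2^{R'\nu}\to\F_2^R$ be the code of Section~\ref{sec:prelim}. It exists because $R'\nu\le\beta R$.
\smallskip\hrule\smallskip
For each row $i$:
\begin{enumerate}
\item Write $T_i(x)=(\sigma_{i,1},\dots,\sigma_{i,R})$.
\item For $p\in[R]$, let $b_{i,p}=\sum_g\Gad_g(x,\sigma_{i,p})$, where $g$ ranges over the classes containing $i$.
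\item Output $T'_i(x)=\Enc^{\mathsf T}(b_{i,1},\dots,b_{i,R})$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:stage}
The table $T'$ has degree at most $(\nu+1)D+O(G^2\nu)$. Suppose that $X$ has entropy at least $M^2+5G^2JM\cdot BuR$, a quantity of the form $uR\cdot(BD)^{O(1)}$. If $T$ is $u$-dense, then $T'$ is $Bu$-unbiased for the same set of good rows.
\end{lemma}

\begin{proof}
We have
\[
\Gad_g(x,\sigma_{i,p}(x))=\sum_{\sigma\in[N]}\one[\sigma_{i,p}(x)=\sigma]\cdot\Gad_g(x,\sigma).
\]
By Lemma~\ref{lem:gaddeg}, this has degree at most $\nu D+\Delta_1+\Gamma$, which proves the degree bound.

Consider a parity of $T'$ that involves exactly the rows in a set $S$ of $v\le Bu$ good rows. Let $a_i\ne0$ be its coefficient vector on row $i$. The parity is the sum of $\Gad_g(X,\sigma_{i,p})$ over $i\in S$, over $p$ in the support of $\Enc(a_i)$, and over the classes $g$ containing $i$. This is a sum of at most $vRG$ gadgets.

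Take the class given by Lemma~\ref{lem:class}, and let $C$ be the set of its rows in $S$. The number $m_0$ of gadgets of this class in the sum satisfies
\[
m_0\ge\beta R|C|\ge\beta Rv/(2B).
\]
Call a value $\xi$ of $(T_i(X))_{i\in S}$ \emph{bad} if scanning the seeds of these $m_0$ gadgets against the direction of $X$ rejects more than $m_0/50$ of them.

Badness depends only on the rows in $C$. If those rows were uniform, Lemma~\ref{lem:scan} and~\eqref{eq:gamma0} would bound its probability by $N^{-2\gamma_0R|C|}$. Since $T$ is $u$-dense and $|C|\le u$, the true probability is at most
\[
N^{-\gamma_0R|C|}\le N^{-\gamma_0Rv/(2B)}\le N^{-4R'v}.
\]

Now fix a value $\xi$ that is not bad. On the event $(T_i(X))_{i\in S}=\xi$, the parity equals a sum of gadgets with fixed seeds. By~\eqref{eq:indicator}, the indicator of this event is an average of phases of degree at most $D$. We can therefore apply Lemma~\ref{lem:gad} to the unconditioned source $X$. It shows that $\xi$ contributes at most $2^{-Km_0}\le N^{-2Rv}$ to the bias.

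There are $N^{Rv}$ values $\xi$. So the bias is at most $N^{-4R'v}+N^{-Rv}\le N^{-3R'v}$.
\end{proof}

\subsection{The Correlation Breaker}

We write the rows as pairs $(e,i)\in[N_0]\times[N_0]$.

\begin{theorem}\label{thm:table}
Let $L,R\ge1$ and $B\ge\nu$ be integers. For some $k_0=RB^L(B\nu^L)^{O(1)}$, and provided $k_0\le n$, there is an explicit table of width $R$ and degree $(B\nu^L)^{O(1)}$ with the following property. For every affine source $X$ of entropy at least $k_0$ there is a set $\mathcal G\subseteq[N_0]$ with $|\mathcal G|\ge0.99N_0$ such that the table is $B^L$-unbiased, with good rows $[N_0]\times\mathcal G$.
\end{theorem}

\begin{proof}
Let $R_j=R(C_1B)^{L-j}$ for $0\le j\le L$. Take $\Cond$ from Theorem~\ref{thm:cond} with $\alpha=\gamma_0/2$ and $\delta=1/200$, for entropy $K_0=\lceil(1-\gamma_0)R_0\nu\rceil$. Its output length is at most $(1-\gamma_0/2)R_0\nu+O(\nu)$. This is at most $R_0\nu$, because $R_0\ge\nu$.

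Let row $(e,i)$ of the initial table be $\Cond(x,i)$, padded with zeros to $R_0\nu$ bits. Let $\mathcal G$ be the set of $i$ for which this map has rank at least $K_0$ on the direction of $X$. Then $|\mathcal G|\ge0.99N_0$, and the initial table is $1$-dense and has degree $1$.

Apply Algorithm~\ref{alg:stage} $L$ times. By Lemma~\ref{lem:stage} and~\eqref{eq:flat}, for $j\ge1$ the $j$-th table has width $R_j$ and is $B^j$-unbiased. All degrees are at most $(\nu+1)^L\cdot O(G^2\nu)=(B\nu^L)^{O(1)}$. Moreover $B^jR_j\le RB^LC_1^L\le RB^L\nu^L$. So the stated entropy suffices at every stage.

There are $\poly(n)$ rows, and all widths and gadget parameters are at most $k_0\le n$. Hence the table can be evaluated in polynomial time.
\end{proof}

\section{Selecting Seeds}\label{sec:sel}

Let $\theta=1/50$. Let $p$ be the least even integer that is at least $\nu_0+102$, and let $\lambda=O(\nu)$ be the least power of two that is at least $16p/\theta^2$. Fix an integer constant $\kappa$ with $\theta\kappa\log(n/2)\ge4\nu_0$.

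\begin{algorithm}[H]
\caption{$\Sel(x)$}\label{alg:sel}
\textbf{Input:} $x\in\F_2^n$.\\
\textbf{Output:} A list in $[N]^w$, where $w=\kappa\lambda s$.\\
\textbf{Subroutines and Parameters:} Integers $s,L\ge1$. Let $T$ be the table of Theorem~\ref{thm:table} with $B=\max\{\nu,\lceil(\lambda s)^{1/L}\rceil\}$ and width $R=\kappa+\lceil\nu_0/\nu\rceil$.
\smallskip\hrule\smallskip
For each election $e\in[s]$:
\begin{enumerate}
\item Place each row $(e,i)$, $i\in[N_0]$, in one of $N_0/\lambda$ bins, according to the first $\nu_0-\log\lambda$ bits of $T_{(e,i)}(x)$.
\item The winning bin is the first one that holds at most $\lambda$ rows. Such a bin exists by averaging.
\item Output the last $\kappa$ entries of $T_{(e,i)}(x)$ for each row in the winning bin, in order of $i$. Pad with zeros to a total of $\kappa\lambda$ entries.
\end{enumerate}
\end{algorithm}

Fix an output length $M$ for $\LExt$. We call a list $\xi\in[N]^w$ \emph{useful} for $X$ if, for some set of at least $0.94w$ positions $j$, the maps $\LExt_{\xi_j}$ are jointly onto on the direction of $X$.

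\begin{theorem}\label{thm:sel}
There is a constant $c_3$ such that the following holds. Let $q=s^{1/L}\nu^L$, and suppose $sq^{c_3}\le n$. Then $\Sel$ is explicit and has these properties.
\begin{enumerate}
\item Let $M$ be as in Theorem~\ref{thm:lext}, and let $X$ be an affine source of entropy at least $sq^{c_3}+M^2+wM$. Then $\Sel(X)$ is useful for $X$, except with probability $2^{2-s}$.
\item For all $t\le n$, all affine maps $A_0,\dots,A_t$ and all lists $\xi^0,\dots,\xi^t$, the indicator of the event ``$\Sel(A_jx)=\xi^j$ for all $j$'' has probabilistic degree at most $q^{c_3}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $B\nu^L=q^{O(1)}$ and $\lambda s\le B^L\le\max\{\nu^L,2^L\lambda s\}$. So the table needs entropy $sq^{O(1)}$, has degree $q^{O(1)}$, and is $\lambda s$-unbiased.

\medskip\noindent\textbf{Most elections succeed.}
Let $Y_{e,j}$ be the number of good rows in bin $j$ of election $e$. Say that election $e$ \emph{fails} if $Y_{e,j}<(1-\theta)\lambda$ for some $j$. Put $\mu=\lambda|\mathcal G|/N_0$, so that $(1-\theta/2)\lambda\le\mu\le\lambda$, and define
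\[
\Psi_e=\sum_j\Bigl(\frac{Y_{e,j}-\mu}{\theta\lambda/2}\Bigr)^p .
\]
Then $\Psi_e\ge0$ always, and $\Psi_e\ge1$ when election $e$ fails.

First suppose that the good rows are independent and uniform. With $\tau=\sqrt{p/\lambda}\le1$, we have $\E\exp(\pm\tau(Y_{e,j}-\mu))\le\exp(\mu\tau^2)\le\exp(p)$. Every real $y$ satisfies $y^p\le(p/\tau)^p\exp(\tau|y|-p)$. Hence $\E(Y_{e,j}-\mu)^p\le2(p\lambda)^{p/2}$. So the mean $\psi$ of $\Psi_e$ under the uniform distribution satisfies
\[
\psi\le2N_0\bigl(4p/(\theta^2\lambda)\bigr)^{p/2}\le2N_02^{-p}\le2^{-101}.
\]

Now return to the true distribution. As a function of the good rows of election $e$, $\Psi_e$ is a combination of characters that each involve at most $p$ rows. Since $\Psi_e\ge0$, every coefficient has absolute value at most $\psi$.

Let $\mathcal E$ be a set of $\lceil\theta s\rceil$ elections, and expand $\prod_{e\in\mathcal E}\Psi_e$. Each resulting character involves at most $\lambda s$ rows, so the table's bias bound applies to it. Using $N^R\ge N_0$, we get
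\[
\E\prod_{e\in\mathcal E}\Psi_e\le\Bigl(\psi\,(1+N^R\cdot N^{-3R})^{N_0}\Bigr)^{|\mathcal E|}\le(2\psi)^{|\mathcal E|}\le2^{-2s}.
\]
By a union bound over $\mathcal E$, fewer than $\theta s$ elections fail, except with probability $2^{-s}$. In that case the winning bins contain at least $(1-2\theta)\lambda s$ good rows in total.

\medskip\noindent\textbf{The winners supply independent maps.}
There are at most $(sN_0+1)^{\lambda s}\le2^{3\nu_0\lambda s}$ sets of at most $\lambda s$ good rows from the $s$ elections. Fix one such set, and scan the last $\kappa$ entries of all its rows against the direction of $X$. By~\eqref{eq:flat} and Lemma~\ref{lem:scan}, the probability of more than $\theta w$ rejections is at most
\[
2(2/n)^{\theta\kappa\lambda s}\le2\cdot2^{-4\nu_0\lambda s}.
\]
So, except with probability $2^{1-s}$, this happens for none of the sets. In particular it does not happen for the set of good rows in the winning bins. At least $(1-3\theta)w=0.94w$ entries of $\Sel(X)$ are then accepted. This proves part~1.

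\medskip\noindent\textbf{Degree.}
The indicator that a row lies in a given bin has degree $q^{O(1)}$. Consider an output bit in the $c$-th slot of an election. It is the XOR, over bins $j$ and rows $i$, of the product of four bits:
\begin{itemize}
\item bin $j$ holds at most $\lambda$ rows, and every earlier bin holds more;
\item row $i$ lies in bin $j$;
\item exactly $c-1$ earlier rows lie in bin $j$;
\item the corresponding bit of row $i$.
\end{itemize}
The event in part~2 is an AND of such output bits and their negations. It is therefore computed from polynomials of degree $q^{O(1)}$ by a constant-depth circuit of size $\poly(n)$. The gates are XOR, AND, NOT and thresholds of value at most $\lambda+1$.

Replace each gate by a probabilistic polynomial with sufficiently small error $1/\poly(n)$, using Lemma~\ref{lem:thr} for the thresholds. This multiplies the degree by $\nu^{O(1)}$, and proves part~2.
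\end{proof}

\section{Affine Non-Malleable Extractors for Polylogarithmic Entropy}\label{sec:nm}

\subsection{An Extractor with Short Output}

\begin{algorithm}[H]
\caption{$\anmExt(x)$}\label{alg:nm}
\textbf{Input:} $x\in\F_2^n$.\\
\textbf{Output:} A string of $s$ bits.\\
\textbf{Subroutines and Parameters:} Integers $s,L,t\ge1$. Let $\Sel$, $w$ and $q$ be as in Section~\ref{sec:sel}. For a sufficiently large integer constant $C_2$, set
\begin{gather*}
\Delta=\lceil q^{c_3}\rceil+\nu,\qquad\ell=12\Delta^4,\qquad b=(t+1)\nu w,\qquad E=21b,\qquad R=E/\beta,\\
r_3=R\ell,\qquad r_2=C_2t^3r_3,\qquad r_1=8r_2,\qquad M=8r_1/w.
\end{gather*}
Let $\LExt$ have output length $M$. Let $\CB:\F_2^{r_2}\times\bin^{100E}\to\bin^{8r_3}$ be from Corollary~\ref{cor:cb}, with error $2^{-E}$. Let $\Enc:\F_2^s\to\F_2^R$ be the code of Section~\ref{sec:prelim}.
\smallskip\hrule\smallskip
\begin{enumerate}
\item Let $\xi=\Sel(x)$.
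\item Let $z=(\LExt_{\xi_1}(x),\dots,\LExt_{\xi_w}(x))$ and $y=\Hash^{r_1}_z(x)$.
\item Let $\alpha=\bigl(y|_{88E},\ \Hash^E_{y|_{8E}}(x),\ \Hash^{11E}_{y|_{88E}}(x)\bigr)$.
\item Let $y'=\Hash^{r_2}_y(x)$ and $\sigma=\CB(y',\alpha)$.
\item Cut $v=\Hash^{r_3}_\sigma(x)$ into blocks $v^1,\dots,v^R\in\F_2^\ell$.
\item Output $\Enc^{\mathsf T}\bigl(H_\Delta(v^1),\dots,H_\Delta(v^R)\bigr)$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:short}
There is a constant $c_4$ such that, whenever $s(tq)^{c_4}\le k\le n$, Algorithm~\ref{alg:nm} is an explicit $t$-non-malleable $(k,2^{3-s})$ affine extractor with output length $s$.
\end{theorem}

Note that $M=O(t^4\nu\ell)$ is an integer of size $(tq)^{O(1)}$, and that all strings in the algorithm have length $s(tq)^{O(1)}$. Choose $c_4$ so that Theorem~\ref{thm:sel} applies and $k\ge 24(t+1)r_1+M^2$. The conditionings below reveal at most $16(t+1)r_1$ bits, so every subspace that arises is large enough for Lemma~\ref{lem:hash}.

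Fix an affine source $X$ of entropy at least $k$ and tamperings $A_1,\dots,A_t$, and let $A_0$ be the identity. Let $F_\xi(x)$ be the output of Steps 2--6 when run with a fixed list $\xi$.

\begin{lemma}\label{lem:fixed}
Let $\xi^0,\dots,\xi^t$ be fixed lists, with $\xi^0$ useful for $X$. Let $a_0,\dots,a_t\in\F_2^s$ with $a_0\ne0$, and let $\deg P<\Delta$. Then
\[
\bias\Bigl(P(X)+\sum_{j=0}^t\langle a_j,F_{\xi^j}(A_jX)\rangle\Bigr)\le2^{-18b}.
\]
\end{lemma}

\begin{proof}
A subscript $j$ marks a variable in the computation of $F_{\xi^j}(A_jX)$.

\medskip\noindent\textbf{A uniform string.}
Condition on $z_0,\dots,z_t$. The direction $U_1$ of the resulting source does not depend on their values. Since $\xi^0$ is useful, the $8r_1$-bit string $z_0$ has min-entropy at least $0.94\cdot8r_1\ge8r_1-r_1/2$. By Lemma~\ref{lem:hash}, $\Hash^{r_1}_{z_0}$ is onto on $U_1$, except with probability $2^{1-r_1/2}\le 2^{-E}$. Fix values for which it is onto. Now every $y_j$ is an affine function of the source, and $y_0$ is uniform.

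\medskip\noindent\textbf{The advice strings differ.}
Fix $j\ge1$ and let $d=X+A_jX$, which is never zero. If $\alpha_0=\alpha_j$, then
\[
\Hash^E_{y_0|_{8E}}(d)=0\qquad\text{and}\qquad\Hash^{11E}_{y_0|_{88E}}(d)=0.
\]
We distinguish two cases.

\begin{description}
\item[Case 1.] $d$ has rank less than $10E$ on $U_1$. Then $d$ takes at most $2^{10E}$ values. By a union bound, the second equation holds with probability at most $2^{10E}\cdot2^{1-11E}=2^{1-E}$.
\item[Case 2.] $d$ has rank at least $10E$ on $U_1$. Given $y_0|_{8E}$, the vector $d$ is uniform on a coset of a fixed subspace of dimension at least $2E$. The hash is onto on this subspace except with probability $2^{1-E}$. So the first equation holds with probability at most $3\cdot2^{-E}$.
\end{description}
Thus $\alpha_0\ne\alpha_j$ for all $j\ge1$, except with probability $3t2^{-E}$.

Condition on such values of $\alpha_0,\dots,\alpha_t$, revealing first the prefixes and then the hashes. These are affine queries, with $100(t+1)E$ bits of answers. So $y_0$ retains min-entropy at least $r_1-100(t+1)E$.

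\medskip\noindent\textbf{Breaking the correlation.}
Condition on $y_0,\dots,y_t$. The resulting direction $U_2$ does not depend on their values. The map $\Hash^{r_2}_{y_0}$ is onto on $U_2$, except with probability $2^{100(t+1)E+1-r_2}\le2^{-E}$. Fix values for which it is onto. Now every $y'_j$ is affine and $y'_0$ is uniform. By Corollary~\ref{cor:cb}, $\sigma_0$ is $2^{-E}$-close to uniform given $\sigma_1,\dots,\sigma_t$.

\medskip\noindent\textbf{The hard polynomial.}
Condition on $y'_0,\dots,y'_t$, and then on $v_1,\dots,v_t$. The resulting direction $U_3$ depends on these values only through $\sigma_1,\dots,\sigma_t$. Hence $\Hash^{r_3}_{\sigma_0}$ is onto on $U_3$, except with probability $2^{-E}+2^{1-r_3}\le2\cdot 2^{-E}$.

In that case all tampered outputs are constant, and $v_0$ is a uniform affine function of the source. The parity $\langle a_0,F_{\xi^0}(X)\rangle$ is a sum of at least $\beta R=E$ copies of $H_\Delta$ on disjoint blocks of $v_0$. Theorem~\ref{thm:hard} bounds the remaining bias by $2^{-E}$.

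Altogether the bias is at most $(3t+5)2^{-E}\le2^{-18b}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Split the joint distribution of the $t+1$ outputs according to the value $\boldsymbol\xi=(\xi^0,\dots,\xi^t)$ of $(\Sel(A_jX))_{j=0}^t$. There are at most $2^b$ such values. By Theorem~\ref{thm:sel}, those for which $\xi^0$ is not useful contribute at most $2^{2-s}$ to the statistical distance.

Fix any other value, and let $\chi$ be the indicator of the corresponding event. It has probabilistic degree less than $\Delta$. Lemma~\ref{lem:fixed}, together with Lemma~\ref{lem:leak} for $r=3b$, shows that whenever $a_0\ne0$,
\[
\Bigl|\E\Bigl[\chi(X)\,(-1)^{\sum_j\langle a_j,F_{\xi^j}(A_jX)\rangle}\Bigr]\Bigr|\le2^{-3b}+2^{15b}\cdot2^{-18b}=2^{1-3b}.
\]
These quantities are Fourier coefficients of the measure of the outputs on this event. Replacing the first output by an independent uniform string removes exactly these coefficients and preserves the others. It therefore changes the measure by at most $2^{(t+1)s}\cdot2^{1-3b}$ in $\ell_1$ norm.

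Since $b\ge(t+1)s$, the total statistical distance is at most
\[
2^{2-s}+\tfrac12\cdot2^b\cdot2^{(t+1)s}\cdot2^{1-3b}\le2^{2-s}+2^{-b}\le2^{3-s}.\qedhere
\]
\end{proof}

\subsection{Increasing the Output Length}

We now apply the method of~\cite{GRS06,Sha08} in the presence of tampering.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\gamma\le1/2$, and we round $s$ up to an integer. Let $\alpha=\gamma/5$ and $K=\lfloor(1-3\alpha)k/(t+1)\rfloor$. Constants in this proof may depend on $\gamma$. They are absorbed by the choice of $C$, since $n$ is sufficiently large.

Take $\Cond$ from Theorem~\ref{thm:cond} for entropy $K$, with output length $K'$ satisfying $K\le K'\le(1+\alpha)K+O(s)$. Take $\Ext$ from Theorem~\ref{thm:guv} for $K'$-bit sources of min-entropy $K$. Give both error $2^{-s}$, and let $m_1=O(s)$ be the sum of their seed lengths. For a pair of seeds $u=(u',u'')$, write $\Cond_u(x)=\Cond(x,u')$ and $\Ext_u(z)=\Ext(z,u'')$.

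Let $F$ be the first $m_1$ output bits of the extractor of Theorem~\ref{thm:short}, with parameters
\[
s_1=(t+1)m_1+s+3\qquad\text{and}\qquad L=\bigl\lceil\sqrt{\log s/\log\log n}\,\bigr\rceil.
\]
Its error is $\eps_1=2^{-(t+1)m_1-s}$. Since $s\ge\log n$, it requires entropy
\[
k_1=s_1\bigl(t\,s_1^{1/L}\nu^L\bigr)^{c_4}\le t^{O(1)}\cdot s\cdot2^{O(\sqrt{\log s\cdot\log\log n})}.
\]
The hypothesis on $k$ therefore gives
\begin{equation}\label{eq:budget}
(t+1)K'+k_1\le k\qquad\text{and}\qquad t(K'+m_1)+s+K\le k.
\end{equation}
The final extractor is
\[
x\mapsto\Ext_{F(x)}\bigl(\Cond_{F(x)}(x)\bigr).
\]
Its output length is at least $(1-\alpha)K\ge(1-\gamma)k/(t+1)$.

To bound the error, write $F_j=F(A_jX)$ and
\[
\Lambda=\bigl(F_j,\ \Cond_{F_j}(A_jX)\bigr)_{j=1}^t .
\]
The variable $\Lambda$ determines all the tampered outputs. Let $Y$ be an independent uniform string of $m_1$ bits. We claim that
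\begin{equation}\label{eq:swap}
\bigl(F_0,\Cond_{F_0}(X),\Lambda\bigr)\approx_{2^{-s}}\bigl(Y,\Cond_Y(X),\Lambda\bigr).
\end{equation}

Fix strings $u_0,\dots,u_t$, and condition on any value of $(\Cond_{u_j}(A_jX))_{j=0}^t$. By~\eqref{eq:budget}, the result is an affine source of entropy at least $k_1$. On this source, non-malleability of $F$ gives
\[
\Bigl|\Pr[F_j=u_j\text{ for all }j\ge0]-2^{-m_1}\Pr[F_j=u_j\text{ for all }j\ge1]\Bigr|\le\eps_1 .
\]
Average over the conditioning and sum over $u_0,\dots,u_t$. This bounds the $\ell_1$ distance between the two sides of~\eqref{eq:swap} by $2^{(t+1)m_1}\eps_1=2^{-s}$, which proves the claim.

Finally, $\Lambda$ has $t(K'+m_1)$ bits. By~\eqref{eq:budget}, $X$ has min-entropy at least $K$ given $\Lambda$, except with probability $2^{-s}$. So $\Ext_Y(\Cond_Y(X))$ is $3\cdot2^{-s}$-close to uniform given $\Lambda$. Together with~\eqref{eq:swap}, the error is at most $4\cdot2^{-s}\le\eps$.
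\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

For affine non-malleable extractors at polylogarithmic entropy, we have reduced the error from $n^{-\Omega(1)}$ to $2^{-k^{1-\eta}}$, and raised the output length to within a factor $1-\gamma$ of the optimum. Three questions remain.

The first is to achieve error $2^{-\Omega(k)}$. Each stage of our correlation breaker multiplies the degree by $O(\log n)$, and a stage with branching $B$ needs a $\poly(B)$ factor of extra entropy. Balancing these two costs produces the factor $2^{O(\sqrt{\log s\cdot\log\log n})}$.

The second is to achieve small error at entropy $O(\log n)$. The hard polynomials in our construction have at least logarithmic degree and need polynomially more variables than their degree. So this appears to require a different method.

The third is to prove the analogue of Theorem~\ref{thm:main} for two independent sources. Low-rank matrices would take the place of low-degree polynomials, and a counterpart of Theorem~\ref{thm:hard} for them would be a strong average-case rigidity bound. The recent rigidity theorem for the Walsh--Hadamard matrix~\cite{PH26} may be a starting point.

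\end{document}
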